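\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

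\title[Independence of $\ell$ in the weight-monodromy conjecture]{Discriminants of hyperplane sections and independence of $\ell$ in the weight-monodromy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a $p$-adic field there is one weight-monodromy conjecture for each prime $\ell\neq p$, and another for $p$-adic cohomology. For odd $p$, we prove that all of these conjectures are equivalent. We also prove all of them for varieties with a regular projective model whose special fiber has only ordinary double points. The proofs rest on a comparison of discriminants of hyperplane sections over finite fields.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Weight-monodromy and the choice of $\ell$}

This paper shows that the truth of the weight-monodromy conjecture does not depend on the cohomology theory used to state it. We begin with the conjecture and our results. We then recall the classical approach through positivity, explain what we use in its place, and describe the contents of each section.

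Let $K$ be a finite extension of $\Q_p$, and let $X$ be a smooth proper variety over $K$. For every prime $\ell$, the Galois representation $H^i(X_{\overline K},\Q_\ell)$ has an associated Weil--Deligne representation. For $\ell\neq p$ it comes from Grothendieck's monodromy theorem, and for $\ell=p$ from Fontaine's functor $D_{\mathrm{pst}}$. In both cases we get a vector space with a weight filtration $W$, defined by Frobenius, and a nilpotent operator $N$ that lowers weights by two.

\begin{conjecture}[Deligne \cite{De71} for $\ell\ne p$; Jannsen \cite{Ja}, Mokrane \cite{Mo} for $\ell=p$]\label{conj}
For all $i,r\geq0$, the map $N^r:\operatorname{gr}^W_{i+r}\to\operatorname{gr}^W_{i-r}$ on the representation attached to $H^i(X_{\overline K},\Q_\ell)$ is an isomorphism.
\end{conjecture}

We write $\mathrm{WM}_\ell(X)$ for this statement. It is known in dimension at most two \cite{RZ,Mo,dJ}, for certain threefolds \cite{It04}, and for $p$-adically uniformized varieties \cite{It05}. Scholze proved it for complete intersections in toric varieties when $\ell\neq p$ \cite{Sc}, and the case $\ell=p$ required a separate argument of Binda, Kato and Vezzani \cite{BKV}. Recent work treats hyper-K\"ahler varieties \cite{IZ} and semistable varieties whose log special fiber lifts to characteristic zero \cite{Na26}. In general it is open from dimension three on.

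The Weil--Deligne representations are conjectured to be independent of $\ell$, so one expects that $\mathrm{WM}_\ell$ for one prime implies it for all primes (see for instance \cite[Remark 5.7]{PZ}). The difficulty is that $\mathrm{WM}_\ell$ is a statement about the ranks of certain algebraic correspondences in characteristic $p$, and such ranks are not known to be independent of $\ell$. Our main theorem gives the expected equivalence.

\begin{theorem}\label{thm:main}
Let $p$ be odd, and let $\ell$ and $\ell'$ be any two primes, possibly equal to $p$.
\begin{enumerate}
\item If $\mathrm{WM}_\ell$ holds for all smooth proper varieties of dimension at most $d$ over finite extensions of $\Q_p$, then so does $\mathrm{WM}_{\ell'}$.
\item Let $\cX_d\subset\P^M_{\cO_K}$ be projective and strictly semistable of relative dimension $d$. Let $\cX_d\supset\cX_{d-1}\supset\dots\supset\cX_0$ be successive hyperplane sections, each transverse to the strata of the special fiber of the previous one. If $\mathrm{WM}_\ell$ holds for the generic fibers of all the $\cX_j$, then so does $\mathrm{WM}_{\ell'}$.
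\end{enumerate}
\end{theorem}

In particular, the $p$-adic conjecture is equivalent to Deligne's. For a projective strictly semistable threefold, the hypothesis on the sections in (2) is automatic. We do not prove Conjecture \ref{conj} itself, but the method settles it for nodal degenerations of any dimension, with no condition on the global geometry of the special fiber.

\begin{theorem}\label{thm:nodal}
Let $p$ be odd. Suppose that $X$ has a regular flat projective model over $\cO_K$ whose special fiber has only ordinary double points. Then $\mathrm{WM}_\ell(X)$ holds for every prime $\ell$.
\end{theorem}

\subsection{Saito's approach via positivity}

Suppose that $X$ has a projective strictly semistable model. The weight spectral sequence computes the cohomology of $X$ from a complex $C$, made of the cohomology groups of the strata of the special fiber. Two commuting copies of $\mathfrak{sl}_2$ act on $C$, one coming from $N$ and one from an ample class $L$. Following M.~Saito and Guill\'en--Navarro Aznar \cite{GN}, one uses them to write down a Laplacian $\Box$ on $C$.

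Over the complex numbers, the Hodge--Riemann relations identify the cohomology of $C$ with $\ker\Box$. This kernel is stable under $\mathfrak{sl}_2$, and weight-monodromy follows. Saito showed that the standard conjectures over finite fields would give the conjecture in mixed characteristic as well \cite{SaM}.

We use no positivity. We show instead that weight-monodromy for $X$ and its hyperplane sections forces the generalized kernel of $\Box$ to have the same dimension as the cohomology of $X$, and that this equality implies weight-monodromy in turn. The problem is then about the characteristic polynomial of $\Box$ and no longer about ranks. The operator $\Box$ involves the inverse of $L$, so it is not known to be algebraic, but it is motivated in the sense of Andr\'e \cite{An96}. Thus we need the following input.

\begin{theorem}\label{thm:rational}
Let $p$ be odd. The trace of a motivated endomorphism of the cohomology of a smooth projective variety over $\overline\F_p$ is a rational number. It is the same in crystalline cohomology and in $\ell$-adic cohomology for all $\ell\neq p$.
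\end{theorem}

In characteristic zero, rationality comes from Betti cohomology. In characteristic $p$, Andr\'e works over the field generated by such numbers \cite{An96,An06}. The closest earlier result we know is the proof of Milne's rationality conjecture for abelian varieties \cite{OAI}, which we do not use.

Here is the idea. If Frobenius acts on a quadratic space with no eigenvalue $\pm1$, its characteristic polynomial determines the discriminant. This principle is familiar from the Artin--Tate formula \cite{Ta}; see also \cite{Su}. We apply it to two hyperplane sections, one of which contains a given cycle. It follows that a motivated number sufficiently close to $1$ is a rational multiple of a square. The square root turns out to be motivated again, so the argument can be repeated indefinitely, much as in descent arguments for rational points \cite{St}. Looking at the prime $\ell=2$ then forces rationality.

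\subsection{Outline}

Section \ref{sec:back} collects what we need about motivated classes and Lefschetz pencils. In Section \ref{sec:disc} we compare the discriminants of two hyperplane sections and construct the motivated square root. In Section \ref{sec:rat} we make this comparison uniform in families, and use it to prove Theorem \ref{thm:rational}. Section \ref{sec:wm} returns to $p$-adic fields and proves Theorems \ref{thm:main} and \ref{thm:nodal}.

\section{Background on Lefschetz theory in characteristic $p$}\label{sec:back}

Until Section \ref{sec:wm}, we work over $k=\overline\F_p$ with $p$ odd, and a \emph{variety} is smooth, projective and connected. In this section we fix a ring containing all the traces in Theorem \ref{thm:rational}, and we recall two geometric tools for studying it.

\subsection{Motivated classes}

Let $H_\ell$ be $\ell$-adic cohomology with coefficients $K_\ell=\Q_\ell$ if $\ell\neq p$, and crystalline cohomology with coefficients $K_p=W(k)[1/p]$ if $\ell=p$. These theories satisfy weak and hard Lefschetz, and they have the same Frobenius polynomials \cite{De80,KM}. We omit Tate twists and write $\la a,b\ra=\int ab$. Unless we say otherwise, a class is a family indexed by all primes $\ell$, and an identity holds for each $\ell$. Cycles and ample classes have rational coefficients.

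Let $X$ have dimension $d$ and let $L$ be ample. We write $L^{-j}:H^{d+j}(X)\to H^{d-j}(X)$ for the inverse of $L^j$. Let $\Lambda$ be the operator of degree $-2$ with $[L,\Lambda]=\deg-d$, and put $w=e^Le^{-\Lambda}e^L$. The operator $w$ is self-adjoint and satisfies $wLw^{-1}=-\Lambda$. For a product polarization we have $w_{X\times X'}=w_X\otimes w_{X'}$.

\begin{definition}
A class on $X$ is \emph{motivated} if it is a finite sum of classes $\Gamma_*(w_Z\beta)$, where $Z$ is a polarized variety, $\beta$ is a cycle on $Z$, and $\Gamma$ is a cycle on $Z\times X$. We let $R\subset\prod_\ell K_\ell$ be the set of motivated classes on a point.
\end{definition}

This is Andr\'e's construction \cite[\S2]{An96}, carried out for all $\ell$ at once. Motivated classes are stable under algebraic correspondences and external products, hence under cup products and composition. They are stable under $w$, since $w_X\Gamma_*w_Z\beta=(w_{Z\times X}\Gamma)_*\beta$. On $X\times X$ they are therefore stable under $w(L\otimes1)w^{-1}=-\Lambda\otimes1$. Applying this to the diagonal, we see that $\Lambda$ is a motivated correspondence. So are the K\"unneth projectors and the $L^{-j}$, which are polynomials in $L$ and $\Lambda$.

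It follows that $R$ is a $\Q$-algebra containing the trace of every motivated endomorphism of $H^i(X)$. Theorem \ref{thm:rational} is the assertion that $R=\Q$.

Let $x$ be an $n$-cycle with $Lx=0$ in cohomology, and suppose that $j=d-2n\geq0$. We put
\[\nu_L(x)=(-1)^n\,\frac{j!}{d!}\Big(\int_XL^d\Big)\la x,L^{-j}x\ra\in R.\]

\begin{lemma}\label{lem:span}
The numbers $\nu_L(x)$ with $n\geq1$ span $R$ over $\Q$.
\end{lemma}

\begin{proof}
By definition and polarization, $R$ is spanned by the numbers $\la y,wy\ra$ for $n$-cycles $y$. We use induction on $n$. For $n=0$ these numbers are rational, and the difference of the rulings on $\P^1\times\P^1$ gives a nonzero rational value of $\nu$.

For $n\geq1$, polarize $X\times\P^M$ by $L+H$, where $H$ is the hyperplane class and $M$ is large. The $n$-cycle $x=\sum_{a=0}^n(-1)^aL^ay\times[\P^a]$ is killed by $L+H$. Hence $\la x,wx\ra$ is a rational multiple of $\nu_{L+H}(x)$. On the other hand,
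\[\la x,wx\ra=\sum_a\la L^ay,wL^ay\ra\,\la[\P^a],w[\P^a]\ra.\]
The second factors are nonzero rational numbers, and induction applies to the terms with $a>0$.
\end{proof}

We can always reduce from $L^{-j}$ to $L^{-1}$. For $j\geq1$ and $x\in H^{d+j}(X)$, the identity $(L+H)\sum_{i<j}(-1)^iL^{j-1-i}H^i=L^j$ on $X\times\P^{j-1}$ gives
\begin{equation}\label{eq:shift}
\la x,(L+H)^{-1}x\ra_{X\times\P^{j-1}}=(-1)^{j-1}\la x,L^{-j}x\ra_X.
\end{equation}

\subsection{Lefschetz pencils}

Let $X$ have dimension $2n+1\geq3$. Let $L$ be a very ample line bundle whose sections separate $2$-jets at some point. As $p$ is odd, a general pencil in $|L|$ is a Lefschetz pencil \cite[XVII]{SGA7}.

For smooth $Y\in|L|$, let $V(Y)$ be the orthogonal complement of $H^{2n}(X)$ in $H^{2n}(Y)$. It is a nondegenerate quadratic space. If $i:Y\to X$ is the inclusion, the projector onto $V(Y)$ is $1-i^*L^{-1}i_*$, which is motivated.

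For $\ell\neq p$ and $V\neq0$, the geometric monodromy group of a Lefschetz pencil is generated by reflections and acts absolutely irreducibly on $V$. By \cite[4.4.1, 4.4.9]{De80}, either it is Zariski dense in the orthogonal group, or it is a Weyl group of type $A$, $D$ or $E$ in its reflection representation.

Given a model of $Y\subset X$ over $\F_q$, we write $F$ for $q^{-n}$ times Frobenius on $H^{2n}(Y)$. It is an isometry, and both $F$ and $F^{-1}$ are algebraic.

\begin{lemma}\label{lem:frob}
A Lefschetz pencil over a finite field has infinitely many closed points at which $F$ has no eigenvalue $1$ on $V$. If $\dim V$ is even, we can exclude the eigenvalue $-1$ as well.
\end{lemma}

\begin{proof}
The characteristic polynomial of $F$ on $V$ is independent of $\ell$, so we fix $\ell\neq p$. The conditions are open. By Chebotarev's theorem, it suffices to find one element of the geometric monodromy group satisfying them. This is clear in the Zariski dense case. In a Weyl group, a Coxeter element has no eigenvalue $1$, and in types $A_{2m}$, $E_6$, $E_8$ it has no eigenvalue $-1$. In type $D_{2m}$ we take a signed permutation with characteristic polynomial $(T^2+1)(T^{2m-2}+1)$.
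\end{proof}

Our next lemma uses an argument of Gabber \cite{Ga}.

\begin{lemma}\label{lem:integral}
Every element of $R$ is $\ell$-integral for almost all $\ell$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:span} and \eqref{eq:shift}, it is enough to treat $\la x,L^{-1}x\ra$, with $(X,L)$ as above and $x$ an integral $n$-cycle. Choose $Y$ over a field of definition of $x$ so that $F$ has no eigenvalue $1$ on $V(Y)$. The generalized $1$-eigenspace $T$ of $F$ on $H^{2n}(Y)$ then lies in $H^{2n}(X)$, and it contains $L^{-1}x$.

The projector onto $T$ is a fixed rational polynomial in $F$. Working modulo torsion, the lattice $T\cap H^{2n}(Y,\Z_\ell)$ is therefore unimodular for almost all $\ell$. It equals $T\cap H^{2n}(X,\Z_\ell)$, because restriction to $Y$ has torsion-free cokernel by weak Lefschetz. The class $L^{-1}x$ pairs integrally on $Y$ with this lattice, so it belongs to it.
\end{proof}

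\subsection{Smoothing cycles}

We will use the following form of Kleiman's smoothing theorem \cite{Kl}. Connectedness matters for us, so we include the proof.

\begin{lemma}\label{lem:smooth}
Let $X$ have dimension $d$, let $h$ be ample, and let $x$ be an $n$-cycle with $1\leq n\leq d/2$. There is an irreducible family of smooth connected subvarieties $W\subset X$ of class $mx+m'h^{d-n}$, with $m,m'\in\Q$ and $m\neq0$. If $2n<d$, two general members are disjoint.
\end{lemma}

\begin{proof}
Put $c=d-n$. We may assume that $h$ is integral and that $x=\sum m_i[Z_i]$ with $m_i\in\Z$. The class $\sum m_i[\cO_{Z_i}]\in K_0(X)$ has no Chern classes in degrees $1,\dots,c-1$, and its $c$th Chern class is a nonzero multiple of $x$. Adding line bundles $\cO(ah)$ and then twisting, we obtain a vector bundle $\mathcal E$ with $\cO_{\P(\mathcal E)}(1)$ very ample, whose $c$th Segre class has the required form.

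Let $e$ be its rank. By Bertini, the intersection $W$ of $e+c-1$ general members of $|\cO_{\P(\mathcal E)}(1)|$ is smooth and connected of dimension $n$. Its fibers over $X$ are linear spaces. They are nonempty in codimension $c$, and positive-dimensional in codimension $2(c+1)>d$. Hence $W\to X$ is a closed immersion. Two general choices meet in codimension $2c$, which exceeds $d$ if $2n<d$.
\end{proof}

\section{Discriminants of hyperplane sections}\label{sec:disc}

Throughout this section $X$ has dimension $2n+1\geq3$, the line bundle $A$ is twice a very ample one, and $L=3A$. We write $b=\dim V(Y)$ for smooth $Y\in|L|$. Our aim is to build motivated generators of the line $\bigwedge^bV(Y)\subset H^{2nb}(Y^b)$ for two different $Y$, and to compare their norms. We first show that such a generator can be moved from one section to another.

\subsection{Transporting the determinant}

The next result is an instance of Andr\'e's deformation principle \cite{An96,An06}. We need it with coefficients in the ring $R$, where division is not available, so we prove it by an explicit formula.

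\begin{proposition}\label{prop:transport}
Assume that $b\geq2$, and let $Y,Y'\in|L|$ be smooth. For each motivated class $\omega\in\bigwedge^bV(Y)$, there is a motivated class $\omega'$ on $Y'^b$ such that, for all $\ell\neq p$, we have $\omega'\in\bigwedge^bV(Y')$ and $\la\omega',\omega'\ra=\la\omega,\omega\ra$.
\end{proposition}

\begin{proof}
The tangent hyperplanes to the dual variety of $X$ correspond to points of $X$, so they do not all pass through $Y$. Hence a general pencil through $Y$ is a Lefschetz pencil, and likewise for $Y'$. Passing through a general member of $|L|$, we may assume that $Y$ and $Y'$ lie on one Lefschetz pencil. Fix $\ell\neq p$. No geometric choice below depends on $\ell$.

\emph{Step 1: a semistable family.} Let $B\to\P^1$ be the double cover defined by the determinant of the monodromy. It is branched exactly at the critical values. The local system $V$ extends to a lisse sheaf on $B$ with constant determinant. Since $V$ is irreducible of rank at least $2$ on the original base, $H^0(B,V)=H^2(B,V)=0$.

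Let $\cW$ be the blow-up of $X\times B$ at the nodes of the singular fibers, with exceptional divisors $E_s$. Let $i:\cY\to\cW$ be the strict transform of the family, and $f:\cY\to B$ the projection. Then $\cY$ is smooth. Each singular fiber of $f$ is the union of two smooth components meeting transversally. One is a quadric $Q$ of dimension $2n$, and the intersection is a hyperplane section $Q_0$ of $Q$. Writing $\Phi$ for the class of a fiber over $B$, the class of $\cY$ in $\cW$ is
\[\xi=L+2\Phi-2\sum E_s.\]
It is ample relative to $B$.

\emph{Step 2: an eigenvector for $\xi$.} By the decomposition theorem \cite{BBD}, there is a class $\iota\in H^{2n}(\cY,f^*V)$ whose restriction to each smooth fiber is the identity tensor in $V\otimes V$. For $m=n,n+1$ we have
\[H^{2m}(\cW,V)=\big(H^{2m-1}(X)\otimes H^1(B,V)\big)\oplus\bigoplus_sV_s\cdot E_s^m.\]
Multiplication by $\xi$ acts as $L$ on the first summand and as $-2E_s$ on the others. All these classes vanish on smooth fibers. After changing $\iota$ by a class restricted from $\cW$, we may therefore assume that
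\[\psi:=i_*\iota\in H^{2n+1}_{\mathrm{prim}}(X)\otimes H^1(B,V).\]

A primitive class $a\in H^{2n+1}(X)$ vanishes on every member of the pencil \cite[XVIII]{SGA7}. Thus $i^*a$ lies in the first step of the Leray filtration for $f$. Consequently $\xi\iota=i^*\psi$ lies in the second step, which is the image of $H^2(B,R^{2n}f_*\Q_\ell\otimes V)=H^2(B,V\otimes V)$. This means that
\begin{equation}\label{eq:eigen}
\xi\iota=\varphi\iota\quad\text{for some }\varphi\in H^2(B,\operatorname{End}V).
\end{equation}

We claim that $e=\int_B\tr\varphi$ is an integer independent of $\ell$. Contracting the coefficients, we have $e=\int_\cY\xi\iota\cdot\iota=\int_\cW\psi\cdot\psi$. View $\psi$ as the map $a\mapsto f_*(\iota\cdot i^*a)$ from $H^{2n+1}_{\mathrm{prim}}(X)$ to $H^1(B,V)$. It sends $a$ to the $V$-component of the class of $i^*a$ in $H^1(B,R^{2n}f_*\Q_\ell)$. The other component lies in $H^1(B)\otimes H^{2n}(X)$, and it vanishes because $i^*a$ comes from the family over $\P^1$. As $\cY\to X$ has degree $2$, the map $\psi$ multiplies the intersection pairing by $\pm2$. Hence $e=\pm2\dim H^{2n+1}_{\mathrm{prim}}(X)$, with a universal sign.

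We also note that $\iota$ vanishes on each $Q_0$. Indeed, $\xi|_Q$ is twice the hyperplane class, so \eqref{eq:eigen} shows that $\iota|_Q$ is primitive.

\emph{Step 3: the fiber power.} Let $P$ be the $b$-fold fiber power of $\cY$ over $B$. It is toroidal, with local equations $x_1y_1=\dots=x_my_m$. Star subdivisions at new rays give a projective resolution $Z\to P$, together with an exceptional divisor $D$ such that $-D$ is relatively ample \cite{KKMS}. Each component of $D$ maps into a locus where some coordinate lies in some $Q_0$. For suitable rational $\epsilon>0$ and $s\gg0$, the class
\[L_Z=\sum_{m=1}^b\mathrm{pr}_m^*\xi-\epsilon D+s\Phi\]
is ample on $Z$.

Extend $\omega$ to a flat section of $\bigwedge^bV$, and contract it with $\prod_m\mathrm{pr}_m^*\iota$. We obtain a class $\Omega\in H^{2nb}(Z)$ that restricts to this flat section on the smooth fibers. As $\iota$ vanishes on each $Q_0$, we have $D\Omega=0$. An endomorphism acts on the determinant through its trace, so \eqref{eq:eigen} gives $L_Z\Omega=(e+s)\Phi\Omega$.

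Let $u:Y^b\to Z$ and $u':Y'^b\to Z$ be the inclusions. Then $\Phi\Omega=u_*\omega$, and $\dim Z=2nb+1$. So the motivated class
\[\omega'=(e+s)\,u'^*L_Z^{-1}u_*\omega\]
equals $u'^*\Omega$ for each $\ell\neq p$. It is the parallel transport of $\omega$, and it has the same norm.
\end{proof}

\subsection{Hyperplane sections containing a subvariety}

We now name the property that a comparison of discriminants will give.

\begin{definition}
A unit $u\in R^\times$ is \emph{good} if there are $q\in\Q_{>0}$ and $y\in R$ such that $u_\ell=qy_\ell^2$ for all $\ell\neq p$, and $u_p/q$ has even valuation.
\end{definition}

The good units form a group containing $\Q_{>0}$.

\begin{proposition}\label{prop:disc}
Let $C_1,C_2\subset X$ be disjoint smooth connected subvarieties of dimension $n$, whose ideal sheaves become globally generated after twisting by $A$. Suppose that they have the same class $c$ and the same value of
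\[r=\int_{C_a}c_n(\cN_{C_a/X}-L),\]
and that $(-1)^nr>0$. Put $\kappa=1$ if $b_{2n}(X)$ is odd and $\kappa=2$ if it is even. If
\[u=1-\frac\kappa r\la c,L^{-1}c\ra\]
is a unit of $R$, then it is good.
\end{proposition}

\begin{proof}
Let $m\in\{0,1,2\}$, and let $\tilde X$ be the blow-up of $X$ along $C_1,\dots,C_m$, with exceptional divisor $E$. Our assumptions make $L-E$ very ample, and its sections separate $2$-jets at a general point. A general $Y\in|L|$ containing the $C_a$ is smooth, since $\cN^\vee\otimes L$ is globally generated of rank $n+1>n$. Its strict transform $\tilde Y\in|L-E|$ is its blow-up along the $C_a$.

Let $v_a$ be the projection of $[C_a]$ to $V(Y)$. The self-intersection of $C_a$ in $Y$ is $r$, so
\[\la v_a,v_{a'}\ra=r\delta_{aa'}-\la c,L^{-1}c\ra.\]
Let $G$ be the determinant of this $m\times m$ matrix.

By the blow-up formula, the image of $H^{2n}(\tilde X)$ in $H^{2n}(\tilde Y)$ is spanned by $H^{2n}(X)$, the classes $[C_a]$, and the exceptional summands of $H^{2n}(\tilde Y)$. Here $[C_a]$ comes from the $n$th power of the exceptional divisor over $C_a$. Weak and hard Lefschetz on $\tilde X$ now give an orthogonal decomposition into nondegenerate spaces
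\[V(Y)=\la v_1,\dots,v_m\ra\oplus V(\tilde Y),\]
with the $v_a$ linearly independent. Taking $m=2$ shows that $b\geq2$. Since $L$ is divisible by $2$, the Euler characteristic of $Y$ is even, and therefore $b\equiv b_{2n}(X)\pmod2$.

Suppose that $b-m$ is even. By Lemma \ref{lem:frob} we can choose $Y$, over a finite field of definition of the $C_a$, so that $F$ has no eigenvalue $\pm1$ on $V(\tilde Y)$. The eigenvalues have absolute value $1$, so
\[\delta=\det\big(F-F^{-1}\mid V(\tilde Y)\big)\]
is a positive rational number, independent of $\ell$. The skew-adjoint operator $F-F^{-1}$ on $V(Y)$ kills the $v_a$. It thus defines a motivated class $\phi\in\bigwedge^2V(Y)$ that lies in $\bigwedge^2V(\tilde Y)$. The square of a Pfaffian is a determinant, so the motivated class
\[\omega=\frac{\phi^{(b-m)/2}}{((b-m)/2)!}\wedge v_1\wedge\dots\wedge v_m\]
has norm $\delta G$ for the standard form on $\bigwedge^bV(Y)$.

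We apply this construction twice. The first time we take $m=\kappa$, so that $G=r^\kappa u$. The second time we arrange for the Gram determinant $G'$ to be rational. If $\kappa=2$, we take $m=0$ and $G'=1$. If $\kappa=1$, we take a single smooth complete intersection of $n+1$ members of $|A|$, for which
\[G'=(-1)^n\frac{2^{n+1}}3\int_XA^{2n+1}.\]
In both cases $G'$ has the sign of $r^\kappa$. Let $Y'$, $\delta'$ and $\omega'$ be the resulting data.

By Proposition \ref{prop:transport}, we can transport $\omega$ to a motivated class $\omega''$ on $Y'^b$. Put $y=\la\omega'',\omega'\ra/(\delta'G')\in R$. For $\ell\neq p$ we have $\omega''=y\omega'$, and so $\delta G=y^2\delta'G'$. This gives $u_\ell=qy_\ell^2$ with $q=\delta'G'/(\delta r^\kappa)>0$.

For $\ell=p$, the class $\omega$ shows that $H^{2n}(Y)$ has discriminant $\delta G\cdot\operatorname{disc}H^{2n}(X)$ modulo squares, and similarly for $Y'$. Both discriminants have even valuation, by Poincar\'e duality for integral crystalline cohomology \cite{Be}. So $u_p/q$ has even valuation.
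\end{proof}

\section{Rationality of motivated traces}\label{sec:rat}

Proposition \ref{prop:disc} shows that $1-tg$ is good for certain $g\in R$ and certain small $t$. To iterate it, we need every $g$ and every small rational $t$, with a bound that is uniform as $g$ varies in a family. We first define the relevant families. We then obtain the uniform statement by blowing up, and finish with a descent argument.

\subsection{Bounded sets}

\begin{definition}
A subset of $R$ is \emph{controlled} if it is contained in a set $\{\nu_L(x):L\in\cL\}$. Here $x$ is a fixed cycle of positive dimension on a fixed variety, and $\cL$ is a set of rational classes that kill $x$ and lie in a compact subset of the ample cone. A subset is \emph{bounded} if it is contained in $S_1-S_2$ for controlled sets $S_1$ and $S_2$.
\end{definition}

\begin{lemma}\label{lem:controlled}
Sums and products of controlled sets are controlled, as is the set of rational numbers in a compact subinterval of $(0,\infty)$. Sums and products of bounded sets are bounded, as are finite subsets of $R$ and sets of rational numbers of bounded absolute value.
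\end{lemma}

\begin{proof}
If $Lx=0$ and $L'x'=0$, then
\[(L+L')^{j+j'}\big(L^{-j}x\otimes L'^{-j'}x'\big)=\binom{j+j'}j\,x\otimes x'.\]
Hence $\nu_{L+L'}(x\times x')=\nu_L(x)\nu_{L'}(x')$, which handles products.

Blow up $\P^1\times\P^1$ at $(0,0)$ and $(\infty,\infty)$, and let $\eta=E_1-E_2$. For $a\geq3$ the class $aH_1+3H_2-E_1-E_2$ is ample, kills $\eta$, and gives $\nu(\eta)=6a-2$. Rescaling $\eta$, we obtain every compact interval of positive rationals.

In particular, we can raise the dimension of a cycle without changing its value, by taking its product with $\eta/4$ for $a=3$. For sums we may thus assume that $x$ and $x'$ have the same dimension. A point has $\nu=1$, and the cross terms vanish for degree reasons, so
\[\nu_{L+L'}(x\times\mathrm{pt}+\mathrm{pt}\times x')=\nu_L(x)+\nu_{L'}(x').\]
The assertions about bounded sets follow from these facts and Lemma \ref{lem:span}.
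\end{proof}

\subsection{Blowing up a cycle}

In this subsection, all scalar parameters are rational.

\begin{proposition}\label{prop:blowup}
For each controlled set $S$ there is $t_1>0$ with the following properties.
\begin{enumerate}
\item For $g\in S$ and $0<t\leq t_1$, the element $1-tg$ is a unit. For each $t_0>0$, the set of all $g/(1-tg)$ with $g\in S$ and $t_0\leq t\leq t_1$ is controlled.
\item For $g\in S$ and $0<t\leq t_1$, the unit $1-tg$ is good.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S$ be controlled by an $n$-cycle $x_0$ on $X_0$, with polarizations $L_0\in\cL$. After taking the product with the cycle $\eta/4$ above, we may assume that an involution $\sigma$ of $X_0$ fixes each $L_0$ and sends $x_0$ to $-x_0$. Choose $W\subset X_0$ by Lemma \ref{lem:smooth}, using a $\sigma$-invariant class $h$.

Put $X=X_0\times\P^1$, $x=x_0\times\mathrm{pt}$ and $L=L_0+\lambda H$ with $\lambda\geq1$. Then $g=\nu_L(x)$ does not depend on $\lambda$. Let $d=\dim X$, $j=d-2n\geq1$ and $c=n+j$. The subvarieties $W_+=W\times\{0\}$ and $W_-=\sigma W\times\{\infty\}$ are disjoint of codimension $c$, and $[W_+]-[W_-]=2mx$.

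Let $\tilde X$ be the blow-up along both, with exceptional divisors $E_\pm$, and put
\[\tilde L=L-\epsilon(E_++E_-),\qquad\rho=\int_{W_+}c(\cN_{W_+/X})\,(1+L/\epsilon)^{-j}.\]
The number $\rho$ does not depend on $\lambda$. Its leading term as $\epsilon\to0$ is $(-1)^n\binom{n+j-1}n\epsilon^{-n}\int_WL_0^n$. We fix $\epsilon>0$ so that $\tilde L$ is ample and $(-1)^n\rho>0$, for all $\lambda\geq1$ and all $L_0$ in the closure of $\cL$.

\emph{Step 1: the inverse of $\tilde L^j$.} Let $i_\pm:E_\pm\to\tilde X$ be the inclusions, let $\zeta=-E_\pm|_{E_\pm}$, and put $\gamma_\pm=i_{\pm*}(\zeta^{j-1}\cdot\mathrm{pt})$, where $\mathrm{pt}$ is the class of a point of $W_\pm$. The pullback of $[W_\pm]$ is $i_{\pm*}\sum_a\zeta^{c-1-a}c_a(\cN)$.

Divide this polynomial in $\zeta$ by $(L+\epsilon\zeta)^j$, which is the restriction of $\tilde L^j$. As $W$ is connected of dimension $n$, the remainder is a multiple of $\zeta^{j-1}\cdot\mathrm{pt}$. Expanding the quotient in powers of $\zeta^{-1}$ shows that the multiple is $\rho$. The same division applies to $\zeta^{c-1}$. We get
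\begin{equation}\label{eq:division}
[W_\pm]=\tilde L^je_\pm+\rho\gamma_\pm,\qquad E_\pm^c=\tilde L^je'_\pm+\rho'\gamma_\pm,
\end{equation}
where $e_\pm,e'_\pm$ are cycles supported on $E_\pm$, and $\rho'=(-1)^{c-1}\int_{W_+}(1+L/\epsilon)^{-j}\neq0$.

For $v\in H^{2n}(X)$, the restriction of $Lv$ to $W_\pm$ vanishes. Hence
\[\tilde L^jv=L^jv-\epsilon^j\sum_\pm\la v,W_\pm\ra\gamma_\pm.\]
Take $v=L^{-j}x$. It is anti-invariant under $\sigma$, so $\la v,W_\pm\ra=\pm m\la v,x\ra$. Using \eqref{eq:division}, we find
\[\tilde L^j\Big(v-\frac{\epsilon^j}\rho\sum_\pm\la v,W_\pm\ra e_\pm\Big)=\Big(1-\frac{2m^2\epsilon^j}\rho\la x,L^{-j}x\ra\Big)x=(1-tg)\,x,\]
where
\[t=\frac{2m^2\epsilon^j\,d!}{|\rho|\,j!\int_XL^d}=\frac{t(L_0)}\lambda.\]
Here $t(L_0)$ is a positive rational number, bounded above and away from zero on $\cL$.

Hard Lefschetz on $\tilde X$ shows that $1-tg$ is nonzero for each $\ell$. The class $x$ restricts to zero on $W_\pm$, because $c>n$. It follows that $\tilde Lx=0$ and that
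\begin{equation}\label{eq:resolvent}
\nu_{\tilde L}(x)=\frac{\int\tilde L^d}{\int L^d}\cdot\frac g{1-tg}.
\end{equation}
Let $t_1>0$ be a lower bound for the $t(L_0)$. Every $t\in[t_0,t_1]$ is attained by a rational $\lambda\geq1$ in a bounded range. Since $(1-tg)^{-1}=1+tg/(1-tg)$, part (1) follows from \eqref{eq:resolvent} and Lemma \ref{lem:controlled}.

\emph{Step 2: moving $t$.} From now on $L_0$, and hence $g$, is fixed. We show that the class of $1-tg$ modulo good units is constant on $(0,t_1]$. Let $t\in[t_0,t_1]$, and put $\tilde g=g/(1-tg)$.

The class $\alpha=E_+^c-E_-^c=(E_+-E_-)(E_++E_-)^{c-1}$ is a product of $c$ divisors, which we call $D'_0,\dots,D'_{c-1}$. By \eqref{eq:division}, it differs from $(2m\rho'/\rho)x$ by $\tilde L^j$ times a cycle. Let $X'=\tilde X\times\P^{j-1}$, with the product polarization $L'$. Its dimension is $2n'+1$, where $n'=c-1$. By \eqref{eq:shift} and \eqref{eq:resolvent},
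\begin{equation}\label{eq:alpha}
(-1)^{n'}\la\alpha,L'^{-1}\alpha\ra\in\Q+\Q_{>0}\,\tilde g.
\end{equation}

Put $D_a=L'/4+\epsilon'D'_a$. We choose $\epsilon'>0$ so that $D_a$ and $L'/3-D_a$ are ample for all $t\in[t_0,t_1]$. Let $0<\mu\leq1$, and let $M$ be a sufficiently divisible positive integer. We apply Proposition \ref{prop:disc} to the line bundle $ML'$ and two general complete intersections of type $(M\mu D_0,MD_1,\dots,MD_{n'})$.

Up to the common factor $M^{2n'+1}$, the two numbers in that proposition are
\[r=\mu(r_0+\mu r_1),\qquad\mu^2\Big\la\prod D_a,L'^{-1}\prod D_a\Big\ra,\]
where $r_1$ is rational and
\[r_0=\int D_0\cdots D_{n'}\prod_{a\geq1}(D_a-L')\]
has sign $(-1)^{n'}$. The class $\prod D_a$ differs from $\epsilon'^c\alpha$ by $L'$ times a cycle. So \eqref{eq:alpha} shows that, for small $\mu$, the element $u$ of Proposition \ref{prop:disc} is a positive rational multiple of
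\[1-t'\tilde g=\frac{1-(t+t')g}{1-tg},\qquad t'=\frac{\beta\mu}{1+\beta'\mu}.\]
The numbers $\beta>0$ and $\beta'$ are rational. They do not depend on $\mu$, and they vary continuously with $t$ on the real interval $[t_0,t_1]$, as do $r_0$ and $r_1$.

As $\mu$ varies, $t'$ therefore takes every rational value in an interval $(0,\delta)$ that is independent of $t\in[t_0,t_1]$. If $t+t'\leq t_1$, the displayed ratio is a unit by (1), so it is good. This proves that the class of $1-tg$ is constant.

\emph{Step 3: one value of $t$.} It remains to find a single $t\in(0,t_1]$ for which $1-tg$ is good. Take $\lambda=1$, and let $L''$ be the product polarization on $X\times\P^{j-1}$. Apply Lemma \ref{lem:smooth} to the $n'$-cycle $x\times\P^{j-1}$ with $h=L''$. We get disjoint subvarieties $C_1,C_2$, to which Proposition \ref{prop:disc} applies for the line bundle $ML''$ with $M$ large and divisible. Indeed,
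\[r=(-1)^{n'}M^{n'}\int_{C_1}L''^{n'}+O(M^{n'-1}).\]
By \eqref{eq:shift}, we have $(-1)^{n'}\la C_1,L''^{-1}C_1\ra\in\Q+\Q_{>0}\,g$. Thus $u$ is a positive rational multiple of $1-tg$, where $t>0$ tends to $0$ as $M$ grows. Once $t\leq t_1$, it is a unit and hence good.
\end{proof}

A little algebra now removes the restriction on signs.

\begin{corollary}\label{cor:bounded}
For each bounded set $S$ there is $\delta>0$ such that $1+th$ is good for all $h\in S$ and $|t|\leq\delta$. Moreover, the inverses of these units form a bounded set.
\end{corollary}

\begin{proof}
After multiplying $S$ by the rational numbers in $[-1,1]$, it suffices to treat $1-\delta h$ for one $\delta>0$. Write $h=a-b$, with $a$ and $b$ in controlled sets. We use Lemma \ref{lem:controlled} and Proposition \ref{prop:blowup} repeatedly.

Fix $t>0$ small enough that the elements $g=a/(1-tb)$ form a controlled set. Let $t_1$ be the constant for this set, and fix $0<\tau<t$ with $2\tau\leq t_1$. The elements
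\[g'=(t-\tau)gb+b+\tau ga\]
form a controlled set, and $h(1-\tau g)=g-g'$. For $0<\delta\leq\tau$ we obtain
\[(1-\delta h)(1-\tau g)=\big(1-(\tau+\delta)g\big)(1+\delta g''),\qquad g''=\frac{g'}{1-(\tau+\delta)g}.\]
The elements $g''$ lie in a controlled set that does not depend on $\delta$, and so do their squares. Finally,
\[1+\delta g''=\frac{1-\delta^2g''^2}{1-\delta g''}.\]
For a fixed small $\delta$, we have written $1-\delta h$ as a ratio of products of good units. Each of these units, and each of their inverses, ranges over a bounded set.
\end{proof}

\subsection{Descent}

Let $\bar R$ be the image of $R$ in $\prod_{\ell\neq p}\Q_\ell$. We use the words good and bounded in $\bar R$ for the images of good units and bounded sets.

Let $E=\Q(\theta)$, with $\theta^2=-D$ for a positive integer $D$, be an imaginary quadratic field in which $p$ does not split. Let $T$ be its norm one torus. Call $x\in\bar R$ \emph{small} if the elements $1+ax+bx^2$, for rational $a,b$ with $|a|,|b|\leq2D$, are units whose inverses form a bounded set. By Corollary \ref{cor:bounded}, for any $x\in\bar R$ the element $tx$ is small for all rational $t$ near $0$. For small $x$ we put
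\[z(x)=\frac{1+x\theta}{1-x\theta}\in T(\bar R).\]

\begin{lemma}\label{lem:descent}
If $x$ is small, then $z(x)\in T(\Q)\,T(\bar R)^M$ for every power $M$ of $2$.
\end{lemma}

\begin{proof}
Suppose that $z=z(x)=z_0v^M$, with $z_0\in T(\Q)$ and $v\in T(\bar R)$. We will show that $v\in T(\Q)T(\bar R)^2$. As $T(\Q)$ is dense in the unit circle, we can multiply $v$ by an element of $T(\Q)$ and assume that $(-1)^M/z_0$ has negative real part.

For rational $s\in[0,1]$, put
\[f_s=\Nm(1+sv)=1+s\tr(v)+s^2,\qquad\sigma=(-s)^M/z_0.\]
We have $(1+sv)\sum_{i<M}(-sv)^i=1-\sigma z$, and
\[\Nm(1-\sigma z)=\frac{\Nm(1-\sigma)}{1+Dx^2}\,\Nm\Big(1-\frac{1+\sigma}{1-\sigma}\,\theta x\Big).\]
The real part of $\sigma$ is at most $0$, so $|1-\sigma|\geq1$ and $|1+\sigma|\leq|1-\sigma|$. Since $x$ is small, the right side is a unit whose inverse lies in a bounded set. By Lemma \ref{lem:controlled}, the same is then true of $f_s$. Now
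\[\frac{f_{s'}}{f_s}=1+(s'-s)\,\frac{\tr(v)+s+s'}{f_s}.\]
By Corollary \ref{cor:bounded}, this ratio is good whenever $|s'-s|$ is less than a fixed constant. Since $f_0=1$, we conclude that $f_1$ is good.

Write $f_1=qy^2$ with $q\in\Q_{>0}$. The element $(1+v)/y$ has norm $q$, so $q$ is a local norm from $E$ at each $\ell\neq p$. It is also a norm at infinity. By Hilbert reciprocity and Hasse's norm theorem, $q=\Nm(e)$ for some $e\in E$. Then $v'=(1+v)/(ye)$ lies in $T(\bar R)$, and
\[v=\frac{1+v}{1+\bar v}=\frac e{\bar e}\,v'^2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
For each prime $\ell$ that splits in $E$, choose an isomorphism $T(\Q_\ell)\cong\Q_\ell^\times$, and let $\operatorname{ord}_\ell$ be the resulting valuation. None of these primes equals $p$. The valuation map $T(\Q)\to\bigoplus_\ell\Z$ has finite kernel, and its cokernel is killed by the class number $h_E$.

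Let $x$ be small and let $z=z(x)$. By Lemma \ref{lem:integral}, almost all valuations of $z$ vanish. So $z^{h_E}=z_1z'$, where $z_1\in T(\Q)$ and all valuations of $z'$ vanish. By Lemma \ref{lem:descent}, $z'=z_Mv^M$ with $z_M\in T(\Q)$. The valuations of $z_M$ are divisible by $M$, so $z_M^{12h_E}\in T(\Q)^M$. With $m=12h_E^2$, this gives
\begin{equation}\label{eq:divisible}
z^m=z_*v_*,\qquad z_*\in T(\Q),\quad v_*\in\bigcap_aT(\bar R)^{2^a}.
\end{equation}

The group $\bigcap_aT(\Q_2)^{2^a}$ is finite. Hence the $2$-adic component of $z$ is algebraic over $\Q$, and so is $x_2$. After rescaling, this applies to every $x\in\bar R$.

Next we show that $\bar R\to\Q_2$ is injective. Suppose that $x_2=0$ and $x_\ell\neq0$ for some $\ell\neq p$. Choose $E$ so that $\ell$ splits and $p$ does not. For every rational $t$ near $0$, the $2$-adic component of $z(tx)$ is $1$. In \eqref{eq:divisible}, the element $z_*$ is then a root of unity, and so $\operatorname{ord}_\ell z(tx)=0$. But weak approximation lets us choose $t$ with $tx_\ell\theta$ very close to $1$ in $\Q_\ell$, and then $\operatorname{ord}_\ell z(tx)\neq0$. This is a contradiction.

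Thus $\bar R$ is an algebraic field extension of $\Q$ that embeds in $\Q_\ell$ for all $\ell\neq p$. By Chebotarev's theorem, $\bar R=\Q$.

Finally we treat the crystalline component. Let $g=\nu_L(x)$ be a generator of $R$, with image $\bar g\in\bar R=\Q$. By Proposition \ref{prop:blowup}, $1-tg$ is good for all small rational $t>0$. A rational number that is a square in every $\Q_\ell$ with $\ell\neq p$ is a square. It follows that $1-tg_p$ and $1-t\bar g$ have $p$-adic valuations of the same parity.

These values of $t$ are dense in $\Q_p$. Suppose that $g_p\neq\bar g$. If $\bar g\neq0$, let $t$ approach $1/\bar g$. The first valuation is then constant, while the second takes both parities. If $\bar g=0$, choose $t$ so that $tg_p$ has odd negative valuation. Both cases are contradictions, so $g_p=\bar g$ and $R=\Q$.
\end{proof}

\section{Independence of $\ell$ for weight-monodromy}\label{sec:wm}

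We can now return to $p$-adic fields. Section \ref{sub:wss} recalls the weight spectral sequence and its Laplacian. We prove Theorem \ref{thm:main} in Section \ref{sub:proof} and Theorem \ref{thm:nodal} in Section \ref{sub:nodal}.

\subsection{Background on the weight spectral sequence}\label{sub:wss}

Let $\cX$ be projective and strictly semistable over $\cO_K$, of relative dimension $d$, with generic fiber $X$ and a relatively ample class $L$. Let $X^{(m)}$ be the disjoint union of the $(m+1)$-fold intersections of components of the geometric special fiber.

Let $S_m$ be the irreducible representation of $\mathfrak{sl}_2(\Q)$ with weights $-m,-m+2,\dots,m$. We write $N$ and $N^+$ for its lowering and raising operators. For each prime $\ell$, put
\[C^i=\bigoplus_mH_\ell^{i-m}(X^{(m)})\otimes S_m,\]
and let $C^i_r$ be the part of weight $r$. The operators $L$ and $\Lambda$ on the strata give a second action of $\mathfrak{sl}_2$, which commutes with the first.

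The space $C^i_r$ is the term $E_1^{-r,i+r}$ of the weight spectral sequence. We use the following standard properties. For $\ell\neq p$ see \cite{RZ,SaT}. For $\ell=p$ see \cite{Mo,Na05,Na20}, together with the comparison theorems of \cite{HK,Ts}.
\begin{enumerate}
\item[(W1)] The differential $\partial:C^i_r\to C^{i+1}_{r-1}$ is a signed sum of restriction and Gysin maps, given by the same formula for every $\ell$. It commutes with $N$ and $L$.
\item[(W2)] The sequence degenerates at $E_2$, and $H^i(C)_r$ is the graded piece of weight $i+r$ in the cohomology of $X$, compatibly with $N$. In particular $\dim H^i(C)=b_i(X)$ for every $\ell$.
\item[(W3)] On $H^*(C)$, the operator $L$ is induced by cup product on the generic fiber. It therefore satisfies hard Lefschetz.
\end{enumerate}
So $\mathrm{WM}_\ell(X)$ says that $N^r:H^i(C)_r\to H^i(C)_{-r}$ is always bijective.

As in \cite{GN}, we put
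\[\partial^c=[\Lambda,\partial],\qquad\partial^*=[N^+,\partial^c],\qquad\Box=\partial\partial^*+\partial^*\partial.\]
The operator $\partial$ has weight $-1$ and commutes with $N$, so $[N^+,[N^+,\partial]]=0$. We also have
\[[\partial^*,L]=-[N^+,\partial],\qquad[N,\partial^*]=\partial^c.\]
Together with $\partial^2=0$, these identities show that $\Box$ commutes with $\partial$, $L$ and $N$. It preserves both gradings, so it commutes with $\Lambda$ and $N^+$ as well.

Let $\cK\subset C$ be the generalized kernel of $\Box$. It is stable under all of these operators. The sum of the other generalized eigenspaces is acyclic, so $H^*(\cK)=H^*(C)$.

\begin{lemma}\label{lem:criterion}
The condition $\partial|_\cK=0$ is independent of $\ell$, and it implies $\mathrm{WM}_\ell(X)$.
\end{lemma}

\begin{proof}
The operator $\Box$ is a matrix of motivated correspondences. By Theorem \ref{thm:rational}, the traces of its powers on $C^i$ are independent of $\ell$, and hence so is $\dim\cK^i$. The condition says that $\dim\cK^i=b_i(X)$ for all $i$. When it holds, $H^i(C)=\cK^i$ is a representation of the $\mathfrak{sl}_2$ generated by $N$ and $N^+$, which gives $\mathrm{WM}_\ell(X)$.
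\end{proof}

\subsection{Changing the prime}\label{sub:proof}

We will prove a converse to Lemma \ref{lem:criterion} by induction on the dimension. Let $\cY\subset\cX$ be a hyperplane section of class $L$ that is transverse to the strata, with generic fiber $Y$. It is again strictly semistable.

\begin{lemma}\label{lem:weak}
For $i\leq d-2$, we have $\dim\cK^i(\cX)=\dim\cK^i(\cY)$.
\end{lemma}

\begin{proof}
We describe $\cK$ in a way that does not involve $d$. Let $P^i\subset C^i$ be the primitive part for $L$. On $P^i$ we can write $\partial=a+Lb$, with $a:P^i\to P^{i+1}$ and $b:P^i\to P^{i-1}$, as for the de Rham complex of a symplectic manifold \cite{TY}. The equation $\partial^2=0$ gives $a^2=b^2=0$, and also $ab+ba=0$ on $P^i$ for $i<d$.

Put $a'=[N^+,a]$ and $b'=[N^+,b]$, and apply $[N^+,-]$ once and twice to these relations. On $P^i$ with $i<d$, all anticommutators among $a,a',b,b'$ vanish, except for
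\[\Delta:=ab'+b'a=-(a'b+ba').\]
It follows that $\Delta$, $T_1=ab'$ and $T_2=-a'b$ commute, and that $T_m^2=\Delta T_m$.

On $P^i$ we have $\partial^*=(d-i+1)b'$. Using $\partial^*L=L\partial^*-[N^+,\partial]$ and taking primitive components, we find
\[\Box|_{P^i}=(d-i+1)ab'+(d-i)b'a-a'b=(d-i)\Delta+T_1+T_2.\]
On a joint generalized eigenspace where $\Delta$ has eigenvalue $\lambda$, each $T_m$ has eigenvalue $0$ or $\lambda$. So for $i<d$, the space $\cK\cap P^i$ is the generalized kernel of $\Delta$.

By weak Lefschetz on the strata, restriction $P^i(\cX)\to P^i(\cY)$ is bijective for $i\leq d-2$ and injective for $i=d-1$. It commutes with $a$, $b$ and $N^+$, so it identifies the two operators $\Delta$ for $i\leq d-2$. The lemma follows from the Lefschetz decomposition of $\cK$.
\end{proof}

\begin{proposition}\label{prop:converse}
Fix $\ell$. If $\partial$ vanishes on $\cK(\cY)$ and $\mathrm{WM}_\ell(X)$ holds, then $\partial$ vanishes on $\cK(\cX)$.
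\end{proposition}

\begin{proof}
Write $\cK=\cK(\cX)$. Lemma \ref{lem:weak} gives $\dim\cK^i=b_i(Y)=b_i(X)$ for $i\leq d-2$. By hard Lefschetz, $\dim\cK^i=b_i(X)$ for $i\geq d+2$ as well. So the only differentials that can be nonzero are
\[\cK^{d-1}\xrightarrow{\ \delta\ }\cK^d\xrightarrow{\ \delta'\ }\cK^{d+1}.\]
As $\partial$ commutes with $L$, we have $L\delta=0$ and $L\delta'=0$. The first equation implies $\Lambda\delta=0$. Put $\Theta=\delta'N^+\delta$. The definition of $\Box$ now reduces to
\[\Box|_{\cK^{d-1}}=-\Lambda\Theta.\]
The map $\Theta$ preserves weights, and it commutes with $N$ because $\delta'\delta=0$. Hence it commutes with $N^+$. In the rest of the proof, representations are those of the $\mathfrak{sl}_2$ generated by $N$ and $N^+$.

We claim that $\ker\Theta=\ker\delta$. By $\mathrm{WM}_\ell(X)$, the space $\ker\delta=H^{d-1}(C)$ is a subrepresentation of $\cK^{d-1}$. If the claim fails, there is a lowest weight vector $e\in\ker\Theta$, of weight $-m$ say, with $\delta e\neq0$. Then $\delta e$ is a lowest weight vector of weight $-m-1$. Put $v=(N^+)^{m+1}\delta e$. As $[N^+,\delta]$ commutes with $N^+$, we have
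\[\delta'v=(m+1)\,\Theta(N^+)^me=0.\]

So $v$ is a cocycle of weight $m+1$, and $N^{m+1}v=c\,\delta e$ for some $c\neq0$. By $\mathrm{WM}_\ell(X)$ in degree $d$, we get $v=\delta e'$ with $e'$ of weight $m+2$. In the representation $\cK^{d-1}/\ker\delta$, we then have $N^{m+1}e'=ce\neq0$ and $N^{m+2}e'=0$. This is impossible, because $N^{m+2}$ is injective in weight $m+2$. The claim follows.

Now suppose that $\Theta\neq0$. The map $\Lambda$ is injective on $\cK^{d+1}$, so $\Lambda\Theta$ is nonzero and nilpotent. Hence there is a nonzero $u=\Lambda\Theta u_0$ with $\Theta u=0$. By the claim, $u$ is a nonzero class in $H^{d-1}(C)$. But $L\Theta u_0=0$, so $Lu=\Theta u_0\in\im\delta'$. This contradicts (W3).

Therefore $\Theta=0$ and $\delta=0$. Finally $\dim\cK^{d+1}=\dim\cK^{d-1}=b_{d-1}(X)=b_{d+1}(X)$, so $\delta'=0$ too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (2), the differential vanishes on $\cK(\cX_0)$. By Proposition \ref{prop:converse} and induction, it vanishes on each $\cK(\cX_j)$ for the prime $\ell$. Lemma \ref{lem:criterion} then gives $\mathrm{WM}_{\ell'}$ for each generic fiber.

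For (1), we may replace $K$ by a finite extension and assume that $X$ is geometrically connected. By de Jong's theorem \cite{dJ}, after a further extension $X$ has an alteration $X'$ with a projective strictly semistable model. Bertini's theorem provides hyperplane sections as in (2) over an unramified extension. So $\mathrm{WM}_{\ell'}(X')$ holds. The cohomology of $X$ is a direct summand of that of $X'$, which gives $\mathrm{WM}_{\ell'}(X)$.
\end{proof}

\subsection{Varieties with nodal reduction}\label{sub:nodal}

For nodal degenerations, the only positivity needed is that of a sum of rational squares.

\begin{proof}[Proof of Theorem \ref{thm:nodal}]
We may assume that $X$ is geometrically connected of dimension $d\geq3$, and that the nodes are rational. Adjoin a square root of a uniformizer and blow up the nodes. We obtain a projective strictly semistable model. The components of its special fiber are the blow-up $Z$ of the original special fiber, and one smooth $d$-dimensional quadric $\bar Q_a$ for each node. The double loci $Q_a=Z\cap\bar Q_a$ are smooth hyperplane sections of these quadrics, and there are no triple points.

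The Gysin map $H^*(Q_a)\to H^{*+2}(\bar Q_a)$ is injective, and restriction to $Q_a$ is surjective, except on the primitive middle cohomology of $Q_a$. So $H^i(C)_{\pm1}=0$ unless $i=d$ and $d$ is odd. Assume then that $d=2n+1$.

Let $\theta_a\in H^{2n}(Q_a)$ be the difference of the two rulings, so that $\theta_a^2=2(-1)^n$. Let $U=\bigoplus_a\Q\theta_a$, and let $\gamma:U\otimes K_\ell\to H^{2n+2}(Z)$ be the Gysin map. Then $H^d(C)_1=\ker\gamma$, the space $H^d(C)_{-1}$ is its dual, and $N$ is induced by the intersection form on $U$. This form is definite. It is therefore enough to prove that $\ker\gamma$ is defined over $\Q$.

By Theorem \ref{thm:rational}, the matrix $G=(\la\gamma\theta_a,L^{-1}\gamma\theta_{a'}\ra)$ has rational entries. We show that $\ker G=\ker\gamma$. Let $\theta\in\ker G$, and put $u=L^{-1}\gamma\theta\in H^{2n}(Z)$. The class $\gamma\theta$ restricts to zero on each $Q_a$, since $\theta_a$ is primitive. As $L|_{Q_a}$ is a positive multiple of the hyperplane class, $u|_{Q_a}$ is a multiple of $\theta_a$. It is also orthogonal to $\theta_a$, because $G\theta=0$. So $u|_{Q_a}=0$.

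Extend $u$ by zero on the $\bar Q_a$. The result is a cocycle in $C^{d-1}_0$, and its product with $L$ is $\pm\partial\theta$. By (W3), it is the boundary of a class in $\bigoplus_aH^{2n-2}(Q_a)$. The Gysin maps to the $\bar Q_a$ are injective in this degree, so that class is zero. Hence $u=0$ and $\gamma\theta=0$.
\end{proof}

\begin{remark}
We used that $p$ is odd in the geometry of quadratic singularities, and again when we passed to the $2$-adic component of $\bar R$. Our proof does not cover $p=2$. It also does not show that the Weil--Deligne representations of an arbitrary variety are independent of $\ell$. Theorem \ref{thm:rational} determines traces, and it gives no information about the ranks of $\partial$ on $\cK$, where $\Box$ is nilpotent.
\end{remark}

\begin{thebibliography}{KKMS}

\bibitem[An96]{An96} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).

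\bibitem[An06]{An06} Y.~Andr\'e, \emph{D\'eformation et sp\'ecialisation de cycles motiv\'es}, J. Inst. Math. Jussieu 5 (2006).

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Be]{Be} P.~Berthelot, \emph{Cohomologie cristalline des sch\'emas de caract\'eristique $p>0$}, Lecture Notes in Math. 407, 1974.

\bibitem[BKV]{BKV} F.~Binda, H.~Kato and A.~Vezzani, \emph{On the $p$-adic weight-monodromy conjecture for complete intersections in toric varieties}, arXiv:2207.00369.

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[De71]{De71} P.~Deligne, \emph{Th\'eorie de Hodge I}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), 1971.

\bibitem[De80]{De80} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

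\bibitem[Ga]{Ga} O.~Gabber, \emph{Sur la torsion dans la cohomologie $\ell$-adique d'une vari\'et\'e}, C. R. Acad. Sci. Paris 297 (1983).

\bibitem[GN]{GN} F.~Guill\'en and V.~Navarro Aznar, \emph{Sur le th\'eor\`eme local des cycles invariants}, Duke Math. J. 61 (1990).

\bibitem[HK]{HK} O.~Hyodo and K.~Kato, \emph{Semi-stable reduction and crystalline cohomology with logarithmic poles}, Ast\'erisque 223 (1994).

\bibitem[It04]{It04} T.~Ito, \emph{Weight-monodromy conjecture for certain threefolds in mixed characteristic}, Int. Math. Res. Not. (2004).

\bibitem[It05]{It05} T.~Ito, \emph{Weight-monodromy conjecture for $p$-adically uniformized varieties}, Invent. Math. 159 (2005).

\bibitem[IZ]{IZ} K.~Ito and H.~Zou, \emph{Semisimplicity, purity and Mumford--Tate conjecture for hyper-K\"ahler varieties}, arXiv:2610.07890.

\bibitem[Ja]{Ja} U.~Jannsen, \emph{On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology}, in Galois groups over $\Q$, MSRI Publ. 16, 1989.

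\bibitem[KM]{KM} N.~Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[KKMS]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, 1973.

\bibitem[Kl]{Kl} S.~Kleiman, \emph{Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}, Publ. Math. IH\'ES 36 (1969).

\bibitem[Mo]{Mo} A.~Mokrane, \emph{La suite spectrale des poids en cohomologie de Hyodo--Kato}, Duke Math. J. 72 (1993).

\bibitem[Na05]{Na05} Y.~Nakkajima, \emph{$p$-adic weight spectral sequences of log varieties}, J. Math. Sci. Univ. Tokyo 12 (2005).

\bibitem[Na20]{Na20} Y.~Nakkajima, \emph{Hirsch weight-filtered log crystalline complex and Hirsch weight-filtered log crystalline dga of a proper SNCL scheme in characteristic $p>0$}, arXiv:2012.12981.

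\bibitem[Na26]{Na26} Y.~Nakkajima, \emph{A wide class of new examples where the monodromy-weight conjecture holds}, arXiv:2612.24613.

\bibitem[OAI]{OAI} OpenAI, \emph{Milne's rationality conjecture for abelian varieties}, preprint, 2026, github.com/openai/math.

\bibitem[PZ]{PZ} A.~Petrov and B.~Zavyalov, \emph{Formality for rigid-analytic spaces satisfying the weight-monodromy conjecture}, arXiv:2607.14517.

\bibitem[RZ]{RZ} M.~Rapoport and T.~Zink, \emph{\"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik}, Invent. Math. 68 (1982).

\bibitem[SaM]{SaM} M.~Saito, \emph{Monodromy filtration and positivity}, arXiv:math/0006162.

\bibitem[SaT]{SaT} T.~Saito, \emph{Weight spectral sequences and independence of $\ell$}, J. Inst. Math. Jussieu 2 (2003).

\bibitem[Sc]{Sc} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

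\bibitem[SGA7]{SGA7} P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, 1973.

\bibitem[St]{St} M.~Stoll, \emph{Finite descent obstructions and rational points on curves}, Algebra Number Theory 1 (2007).

\bibitem[Su]{Su} J.~Suh, \emph{Symmetry and parity in Frobenius action on cohomology}, Compos. Math. 148 (2012).

\bibitem[Ta]{Ta} J.~Tate, \emph{On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'eminaire Bourbaki 306 (1966).

\bibitem[TY]{TY} L.-S.~Tseng and S.-T.~Yau, \emph{Cohomology and Hodge theory on symplectic manifolds: II}, J. Differential Geom. 91 (2012).

\bibitem[Ts]{Ts} T.~Tsuji, \emph{$p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case}, Invent. Math. 137 (1999).

\end{thebibliography}

\end{document}
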